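\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\oM}{\overline M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\title[Pluricanonical maps of the moduli space of curves]{The bicanonical and tricanonical maps of the moduli space of curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

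\begin{abstract}
We prove that, for all sufficiently large $g$, the bicanonical map of the moduli space of curves of genus $g$ is generically finite and the $n$-canonical map is birational for every $n\ge3$. The pluricanonical forms are obtained from lattice points of a Newton--Okounkov body.
\end{abstract}

\maketitle

\section{Introduction}

Denote by $\oM_g$ the coarse moduli space of stable complex curves of genus $g$, and let $Y$ be a smooth projective variety birational to it. The plurigenera
$$
P_n(\oM_g):=\dim H^0(Y,nK_Y)
$$
and the rational maps $\varphi_n$ given by the linear systems $|nK_Y|$ do not depend on $Y$. By the work of J.~Harris, D.~Mumford and D.~Eisenbud~\cite{HM82,EH87} for $g\ge24$, and of G.~Farkas, D.~Jensen and S.~Payne~\cite{FJP20} for $g=22,23$, the map $\varphi_n$ is birational onto its image if $n$ is large enough.

These theorems leave open how large $n$ has to be. The forms constructed in~\cite{HM82,EH87} vanish on a divisor of Brill--Noether type whose Hodge coefficient grows exponentially with~$g$, so that $n$ grows exponentially too. The general results of~\cite{HM06,Tak06,Tsu06} bound $n$ in terms of the dimension. For arbitrary varieties of general type such a bound must grow at least doubly exponentially~\cite{ETW23}. We are not aware of an earlier proof that there is even one $n$ with $P_n(\oM_g)>0$ for infinitely many $g$. We obtain the following answer.

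\begin{theorem}\label{theorem:main}
There exists $g_0$ such that the following holds for all $g\ge g_0$.
\begin{enumerate}
\item The bicanonical map $\varphi_2$ of $\oM_g$ is generically finite, and $P_2(\oM_g)\ge g^{g/3}$.
\item For every $n\ge3$ the map $\varphi_n$ is birational onto its image.
\end{enumerate}
\end{theorem}

Thus, in large genus, no plurigenus vanishes except possibly the first one. Our method does not decide whether $P_1(\oM_g)>0$ or whether $\varphi_2$ is birational, and we do not estimate $g_0$.

The proof goes as follows. In Section~\ref{section:bodies} we show that an interior lattice point of a Newton--Okounkov body of a divisor $L$ produces a section of $K_Y+L$, and we deduce a criterion for birationality. The problem is then to find a body of the canonical class that is sufficiently wide in every direction of the lattice.

We use the standard classes $\lambda$, $\delta=\sum\delta_i$, $\psi_i$ and $\kappa=\kappa_1$ of the moduli stacks, viewed as $\Q$-divisor classes on the coarse spaces. For their basic properties see~\cite{ACG11}. On $\oM_g$ the class $\kappa=12\lambda-\delta$ is ample. For $g\ge4$ we have
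\begin{gather}\label{eq:canonical}
K_{\oM_g}=13\lambda-2\delta-\delta_1,
\end{gather}
and every pluricanonical form on the smooth locus of $\oM_g$ extends to a resolution~\cite{HM82}. In Section~\ref{section:volumes}, by pushing divisors forward along the forgetful maps, we show that in large genus an arbitrarily small multiple of $\lambda$ absorbs the boundary part of~\eqref{eq:canonical}. So we may work with a multiple of $\lambda$ close to $13\lambda$.

In Section~\ref{section:proof} we construct, by induction on the genus, a valuation centered on the locus of irreducible curves with many nodes. A little more than $8\lambda$ gives width one in all the directions normal to this locus. A multiple of $\lambda$ of order $g^{-1/4}$ does the same in all the remaining directions. This implies Theorem~\ref{theorem:main}.

Section~\ref{section:examples} illustrates the criterion on curves and on covers of $\oM_g$.

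\section{Newton--Okounkov bodies}\label{section:bodies}

Let $X$ be a normal $\Q$-factorial projective variety of dimension $N$. We call a valuation $v$ of $\C(X)$ over $\C$ \emph{full} if its value group $\Gamma$ is isomorphic to $\Z^N$ with the lexicographic order. Its residue field is then $\C$. A flag of irreducible subvarieties $Y=Y_0\supset\dots\supset Y_N=\{y\}$ on a birational model of $X$, all smooth at $y$, defines a full valuation by successive orders of vanishing. Conversely, every full valuation arises in this way from a projective birational morphism $Y\to X$~\cite[Theorem~2.9]{CFK17}. Resolving singularities away from $y$, we can take $Y$ smooth. We call it a \emph{flag model} for $v$.

For a $\Q$-divisor $D$, let $v(D)\in\Gamma\otimes\Q$ be the value of its local equation at the center of~$v$. For a big class $A$ put
$$
\Delta_v(A):=\overline{\{v(D)\mid D\ge0,\ D\sim_\Q A\}}\subset\Gamma\otimes\R.
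$$
By~\cite[Theorem~A]{LM09}, this is a compact convex set of volume $\vol(A):=\lim h^0(kA)/k^N$, where $k$ is sufficiently divisible. Note that we omit the usual factor $N!$. Clearly, $\Delta_v(A)+\Delta_v(B)\subset\Delta_v(A+B)$. If $E$ is effective, then $\Delta_v(A+E)$ contains a translate of $\Delta_v(A)$. Taking rational convex combinations, we see that every rational interior point of $\Delta_v(A)$ equals $v(D)$ for an effective $D\sim_\Q A$.

Choose a basis of $\Gamma$, not necessarily related to its ordering. For $k_1,\dots,k_N\ge0$ we call a set $\Delta\subset\R^N$ \emph{$(k_1,\dots,k_N)$-wide} if there is a closed interval $I$ of length $k_1$ such that the slice $\{y\mid(t,y)\in\Delta\}$ is $(k_2,\dots,k_N)$-wide for every $t\in I$. For $N=0$ the condition is that $\Delta$ is non-empty. If all $k_i$ are equal to $c$, we say that $\Delta$ is \emph{$c$-wide}. We will use three properties.
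\begin{itemize}
\item[(W1)] Widths are preserved by translations, are multiplied by $c$ under a dilation by $c$, and add up under Minkowski sums.
\item[(W2)] If a $k$-wide convex set has non-empty interior, then the interior is $(1-\eps)k$-wide for every $0<\eps<1$.
\item[(W3)] Let $\Delta$ be $j$-wide for an integer $j\ge1$. Then $\Delta\cap\Z^N$ has at least $j^N$ points and its convex hull is $(j-1)$-wide. If $j\ge2$, the differences of these points generate $\Z^N$.
\end{itemize}
Property (W1) follows by induction on $N$, and (W2) by contracting towards an interior point. For (W3), apply induction to the slices over $j$ consecutive integers in $I$. An intermediate slice of the convex hull contains a weighted Minkowski sum of the two extreme slices, so (W1) applies to it.

The next lemma is an application of Nadel vanishing along a flag. For related uses of multiplier ideals see~\cite{KL17}.

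\begin{lemma}\label{lemma:lifting}
Let $v$ be the valuation of a flag on a smooth projective variety $Y$, written in the coordinates given by the flag. Let $L$ be a divisor and $D$ an effective $\Q$-divisor such that $L-D$ is ample and $v(D)=a\in\Z_{>0}^N$. Then there is a non-zero $s\in H^0(Y,K_Y+L)$ such that
$$
v(\dv s)=a-(1,\dots,1)
$$
and $\ord_T(s)\ge\ord_T(D)-1$ for every prime divisor $T\subset Y$.
\end{lemma}
\begin{proof}
We show by induction on $N$ that $s$ can be found in the multiplier ideal $\cJ((1-\eps)D)$ for all small rational $\eps>0$. This implies the last inequality. The case $N=0$ is trivial.

We may assume that $S:=Y_1$ is smooth. Indeed, take an embedded resolution of $S$ that is an isomorphism near $y$. Replace $L$ by its pull-back, and $D$ by its pull-back plus a small effective exceptional divisor that restores ampleness. Then apply the birational transformation rule~\cite[Theorem~9.2.33]{Laz04}.

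Write $D=a_1S+D_1$ and $L=a_1S+L_1$, and put $B:=(1-\eps)D_1$. By induction, there is a section $t$ of $\cO_S(K_S+L_1|_S)\otimes\cJ(B|_S)$ with valuation $(a_2-1,\dots,a_N-1)$. Let $\nu\colon Y'\to Y$ be a log resolution of $S+B$, let $S'$ be the strict transform of $S$, and put
$$
\mathcal A:=\nu_*\cO_{Y'}\left(K_{Y'/Y}-\lfloor\nu^*B\rfloor-\nu^*S+S'\right).
$$
Comparing coefficients, we get $\mathcal A\subset\cJ(B+cS)$ for $0\le c<1$. There is an exact sequence
$$
0\to\cJ(B)(-S)\to\mathcal A\to\cJ(B|_S)\to0,
$$
see the proof of~\cite[Theorem~9.5.1]{Laz04}. Twist it by $K_Y+S+L_1$. The divisor $L_1-B=L-D+\eps D_1$ is ample. Hence, by Nadel vanishing, $t$ lifts to a section $s_1$ of $\mathcal A(K_Y+S+L_1)$. Multiply $s_1$ by the $(a_1-1)$-th power of the equation of $S$. The product has the required valuation and, taking $c=1-\eps a_1$, we see that it lies in $\cJ((1-\eps)D)$.
\end{proof}

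If $Y$ is of general type, then a change of the smooth model only translates $\Delta_v(K_Y)$ by a lattice vector.

\begin{proposition}\label{proposition:criterion}
Let $Y$ be a smooth projective variety of general type, and let $v$ be a full valuation of $\C(Y)$ with a chosen basis of its value group.
\begin{enumerate}
\item For $n\ge2$, the set of valuations of the divisors in $|nK_Y|$ contains a translate of the set of interior lattice points of $\Delta_v((n-1)K_Y)$.
\item If the interior of $\Delta_v(2K_Y)$ is $3$-wide, then $|nK_Y|$ defines a birational map for all $n\ge3$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We may assume that $Y$ is a flag model. Write $L:=(n-1)K_Y\sim_\Q A+E$ with $A$ ample and $E$ effective. Let $a$ be an interior lattice point of $\Delta_v(L)$. Its flag coordinates are positive. For a small rational $\eps>0$ the point $a-\eps v(E)$ is interior to $\Delta_v((1-\eps)L)$, so it equals $v(D_0)$ for an effective $D_0\sim_\Q(1-\eps)L$. Apply Lemma~\ref{lemma:lifting} to $D=D_0+\eps E$.

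(2) By part (1) and (W3), there are sections $s_1,\dots,s_l$ of $nK_Y$ such that the differences of their valuations generate $\Gamma$ and the convex hull $\Pi$ of these valuations is $2$-wide. Let $F\subset\C(Y)$ be the field generated by the ratios of all sections of $nK_Y$. Functions with linearly independent valuations are algebraically independent. Therefore, $\C(Y)$ is finite over $F$. Suppose that $F\ne\C(Y)$.

Choose local coordinates $z_1,\dots,z_N$ adapted to the flag, so that $v$ is the lexicographically least exponent. Give them integer weights $w_1\gg\dots\gg w_N=1$, in such a way that the part of lowest weight of each $s_j$ is a single monomial, with exponent $v(\dv s_j)$. The lowest weight is a divisorial valuation $o_1$. Breaking ties lexicographically, we refine it to a full valuation~$v_1$ with values in the group of exponents $\Gamma$, and $v_1(s_j/s_k)=v(s_j/s_k)$.

Every Laurent monomial in $z_1,\dots,z_N$ is the part of lowest weight of an element of $F$. Hence $o_1$ and $o_1|_F$ have the same value group and the same residue field. Since $[\C(Y):F]>1$, the valuation $o_1|_F$ has another extension $o_2$ to $\C(Y)$, which is also divisorial. Extending the valuation induced by $v_1$ on the residue field, we refine $o_2$ to a full valuation $v_2$ with $v_2|_F=v_1|_F$. Its value group contains $\Gamma$ with finite index.

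Replace $Y$ by a smooth model on which $o_1,o_2$ correspond to prime divisors $S_1\ne S_2$. For a $\Q$-divisor $D$ on this or a higher model put $\tau(D):=o_2(D)-o_1(D)$. Then $\tau(S_1)<0<\tau(S_2)$. Since $o_1=o_2$ on $F$, the function $\tau$ takes a single value $\tau_0$ on $|nK_Y|$.

For $i=1,2$ let $Y^{(i)}\to Y$ be a flag model for $v_i$. There are effective $\Q$-divisors $E_i$ on $Y^{(i)}$ such that $(\frac n2-1)K_{Y^{(i)}}-E_i$ is ample, the flag coordinates of $v_i(E_i)$ are positive, and
\begin{gather}\label{eq:tau}
\tau(E_1)>\tau(E_2).
\end{gather}
Indeed, write $(\frac n2-1)K_Y\sim_\Q A+E$ with $A$ ample and $E$ effective. For a small $\eta>0$, pull back $E+\eta S_2$ to $Y^{(1)}$ and $E+\eta S_1$ to $Y^{(2)}$. Add effective exceptional divisors to achieve ampleness. This does not change $\tau$. Finally, add very small effective divisors to achieve positivity.

Consider the divisors $D_i=E_i+\frac12\sum_jt_j\dv s_j$ on $Y^{(i)}$, where $t_j\in\Q_{\ge0}$ and $\sum t_j=1$. The values $v_i(D_i)$ are the rational points of a rational translate of $\frac12\Pi$. This polytope is $1$-wide. So, for each $i$, we can choose the $t_j$ such that $v_i(D_i)\in\Gamma$. Lemma~\ref{lemma:lifting}, applied to $L=(n-1)K_{Y^{(i)}}$, gives an $n$-canonical form $s$ such that $\dv s+S_1+S_2-D_i$ has coefficient zero along $S_i$ and a non-negative coefficient along $S_{3-i}$. Applying $\tau$ for $i=1$ and $i=2$, we obtain
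$$
\tau(E_1)\le\frac{\tau_0}2+\tau(S_1+S_2)\le\tau(E_2).
$$
This contradicts~\eqref{eq:tau}.
\end{proof}

\section{Volumes and forgetful maps}\label{section:volumes}

We need the following auxiliary fact. It requires divisors of slope far below that of the Brill--Noether divisors (cf.~\cite{HM90}), so we prove it in full.

\begin{proposition}\label{proposition:boundary}
For every $T>0$ the class $\kappa-T\delta$ is big on $\oM_g$ for all sufficiently large~$g$.
\end{proposition}

The statement is analogous to the fact that a Weil--Petersson random surface of large genus has, with probability bounded away from zero, no closed geodesic shorter than a given length~\cite{MP19}. The only analytic input in our proof is the growth of the numbers
$$
V_{g,n}:=\int_{\overline{\mathcal M}_{g,n}}\frac{\kappa^{3g-3+n}}{(3g-3+n)!}.
$$
By~\cite[Theorem~1.2]{MZ15}, for fixed $n$ the ratio of $(2\pi^2)^{3g-3+n}V_{g,n}$ to $(2g-3+n)!\,(4\pi^2)^{2g-3+n}/\sqrt g$ has a positive limit as $g\to\infty$. Put $V_g:=V_{g,0}$ for $g\ge2$, and $V_1:=1$. It follows that
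\begin{gather}\label{eq:WP}
g^2V_{g-1}=O(V_g),\qquad V_g=O(V_{g-1,2}),\qquad\sum_{i=1}^{g-1}i(g-i)V_iV_{g-i}=O(V_g/g).
\end{gather}

\begin{lemma}\label{lemma:forgetting}
Let $h\ge3$, let $\pi\colon\oM_{h,n+1}\to\oM_{h,n}$ be the forgetful map, and put $\chi:=2h-2+n$. For any $\Q$-divisor $A$ on $\oM_{h,n}$ and any rational $b>0$ we have
$$
\vol(\pi^*A+b\psi_{n+1})\le b\chi\cdot\vol\left(A+\frac b\chi\kappa\right).
$$
\end{lemma}
\begin{proof}
The class $\psi_{n+1}$ is nef, has degree $\chi$ on a general fiber, and satisfies $\pi_*\psi_{n+1}^2=\kappa$. By continuity of the volume, it suffices to prove that
\begin{gather}\label{eq:forgetting}
\vol(\pi^*A+H)\le d\cdot\vol(A'),\qquad A':=A+\frac1d\pi_*(H^2),
\end{gather}
for an ample class $H$ of degree $d$ on a general fiber. We may assume that $\pi^*A+H$ is big.

Take a flag at a general point $y\in\oM_{h,n}$, pull it back, and complete it by a point of the fiber $C=\pi^{-1}(y)$. Let $D\sim_\Q\pi^*A+H$ be effective, with valuation $(a,a')$, where $a'$ is the last coordinate. The successive restrictions along the flag leave an effective divisor $D_C$ of degree~$d$ on $C$. Hence $0\le a'\le d$.

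Let $S\in|jH|$ be general, for a large and divisible $j$. It meets $C$ transversally at $jd$ points outside $D_C$. Near each of them $S$ maps isomorphically to an analytic neighborhood of $y$, and $D|_S$ has valuation $a$. Therefore, the effective divisor $\frac1{jd}\pi_*(D\cdot S)\sim_\Q A'$ has valuation $a$. So the body of $\pi^*A+H$ is contained in the product of the body of $A'$ and $[0,d]$. This gives~\eqref{eq:forgetting}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:boundary}]
Let $g$ be large and $0\le t\le T+1$. The letter $C$ denotes positive constants depending only on $T$. Put
$$
f_g(t):=\vol(\kappa-t\delta)/V_g.
$$
This function is continuous and non-increasing, and $f_g(0)=1$.

The volume is continuously differentiable on the big cone, and its derivative in the direction of a prime divisor is the restricted volume~\cite[Theorem~A and Corollary~C]{BFJ09}. The latter is at most the volume of the restriction. We apply this on a resolution of $\oM_g$. The exceptional divisors do not contribute, since adding them to a pull-back does not change its volume. Under the gluing maps, $\kappa$ pulls back to $\kappa$, and $\delta$ pulls back to $\delta$ minus the two $\psi$-classes at the node. Thus, whenever $f_g(t)>0$,
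\begin{multline}\label{eq:derivative}
-V_gf_g'(t)\le\vol_{\oM_{g-1,2}}\bigl(\kappa+t(\psi_1+\psi_2)-t\delta\bigr)+\\
+\sum_{1\le i\le g/2}\vol_{\oM_{i,1}}(\kappa+t\psi_1)\vol_{\oM_{g-i,1}}(\kappa+t\psi_1).
\end{multline}

On $\oM_{i,1}$, $i\ge3$, we have $\kappa+t\psi_1=\pi^*\kappa+(1+t)\psi_1$. By Lemma~\ref{lemma:forgetting}, the volume of this class is at most $CiV_i$. This bound is trivially true for $i=1,2$. By~\eqref{eq:WP}, the sum in~\eqref{eq:derivative} is at most $CV_g/g$. On $\oM_{g-1,2}$ we have
$$
\kappa+t(\psi_1+\psi_2)-t\delta=\pi^*(\kappa+t\psi_1-t\delta)+(1+t)\psi_2.
$$
Applying Lemma~\ref{lemma:forgetting} twice, we bound the first term in~\eqref{eq:derivative} by
$$
Cg^2\vol_{\oM_{g-1}}\bigl((1+C/g)\kappa-t\delta\bigr)=Cg^2(1+C/g)^{3g-6}\,V_{g-1}\,f_{g-1}\left(\frac t{1+C/g}\right).
$$
Since $f_{g-1}\le1$ and $g^2V_{g-1}=O(V_g)$, the functions $f_g$ are uniformly Lipschitz. So we can replace the argument of $f_{g-1}$ by $t$ with an error $O(1/g)$. We get, for almost all $t$,
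\begin{gather}\label{eq:differential inequality}
-f_g'(t)\le C\left(f_{g-1}(t)+\frac1g\right).
\end{gather}

Since $\kappa$ is ample, $-f_g'(0)\ge V_{g-1,2}/(2V_g)\ge c$ for an absolute constant $c>0$. The volume is log-concave on the big cone, and therefore $f_g(T+1)\le e^{-c}f_g(T)$. Integrating~\eqref{eq:differential inequality} over $[T,T+1]$, we obtain
\begin{gather}\label{eq:next genus}
f_g(T)\le\frac{C}{1-e^{-c}}\left(f_{g-1}(T)+\frac1g\right).
\end{gather}

Fix the constant $C$ in~\eqref{eq:differential inequality} and an integer $l\ge2e^{CT}$. The average $Q:=\frac1l\sum_{i=1}^lf_{g+i}$ satisfies $Q(0)=1$ and $-Q'\le C(Q+1/l+1/g)$. Hence
$$
Q(T)\ge e^{-CT}-\frac1l-\frac1g\ge\frac{e^{-CT}}2-\frac1g.
$$
On the other hand, if $f_g(T)=0$, then $l$ applications of~\eqref{eq:next genus} give $Q(T)=O(1/g)$. This is impossible for large $g$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:main}}\label{section:proof}

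In Section~\ref{subsection:reduction} we deduce the theorem from a statement that passes from a smaller genus to a larger one. The remaining subsections prove that statement.

\subsection{Reduction to an inductive step}\label{subsection:reduction}

Call a full valuation of $\C(\oM_g)$ \emph{good} if its center is an irreducible curve whose normalization has genus at least $3$ and no non-trivial automorphisms.

\begin{proposition}\label{proposition:step}
Let $g=p+m$ with $p\ge5$ and $2m\ge p$, and let $r$ be a positive integer with $\binom r2\ge m$. Let $u$ be a good valuation of $\C(\oM_p)$ such that $\Delta_u(\lambda)$ is $\alpha$-wide in some basis. Then there are a good valuation $v$ of $\C(\oM_g)$ and a basis of its value group with the following properties, where $\rho$ denotes the projection to the first $m$ coordinates.
\begin{itemize}
\item[(a)] We have $\rho(v(\delta))=(1,\dots,1)$, and $\rho(v(D))\in\R_{\ge0}^m$ for all effective $D$.
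\item[(b)] The body $\Delta_v(\kappa)$ is $(0,\dots,0,R,\dots,R)$-wide, with $m$ zeros, where $R=\min\left(\frac{m\alpha}p,\frac{p-1}{2r}\right)$.
\item[(c)] The set $\rho(\Delta_v(\lambda))$ contains the cube $\left[0,\frac4{33}\right]^m$.
\end{itemize}
\end{proposition}

Assume the proposition, and take $p=\lfloor g^{3/4}\rfloor$ and $r=\lceil\sqrt{2g}\,\rceil+1$. There is $g_1$ such that, for $g\ge g_1$ and $\alpha\le1$, the numerical assumptions hold and
$$
R\ge\frac{\alpha g^{1/4}}4\ge24\alpha.
$$
Put $\Delta:=\Delta_v(\lambda)$. Since $12\lambda=\kappa+\delta$, the set $\frac12\Delta$ contains a translate of $\frac1{24}\Delta_v(\kappa)$. By (W1), the body $\Delta=\frac12\Delta+\frac12\Delta$ is $\min(\frac2{33},\frac R{24})$-wide.

For each $g\ge3$ a flag at a general point gives a good valuation, and the body of the big class~$\lambda$ has non-empty interior. Choose $0<\alpha\le\frac2{33}$ such that a good valuation with an $\alpha$-wide body of $\lambda$ exists for all $3\le g<g_1$. By induction, it then exists for all $g\ge3$. Consequently, for $g\ge g_1$ we have a valuation $v$ satisfying (a)--(c) with $R\ge\alpha g^{1/4}/4$, where $\alpha$ does not depend on $g$.

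Let $g$ be large. By Proposition~\ref{proposition:boundary}, the class $\frac14\lambda-3\delta$ is $\Q$-effective. By~\eqref{eq:canonical},
$$
K_{\oM_g}=\tfrac{51}4\lambda+\left(\tfrac14\lambda-3\delta\right)+(\delta-\delta_1).
$$
Since pluricanonical forms extend to a resolution $Y$, the body $\Delta_v(K_Y)$ contains a translate of~$\frac{51}4\Delta$.

Hence $\Delta_v(2K_Y)$ contains a translate of $25\Delta+\frac12\Delta$. This set has width $\frac{100}{33}>3$ in the first~$m$ directions and width $\frac R{24}>3$ in the others. By (W2), the interior of $\Delta_v(2K_Y)$ is $3$-wide. Part~(2) of the theorem follows from Proposition~\ref{proposition:criterion}.

For part (1), write $\frac{51}4\Delta=12\Delta+\frac12\Delta+\frac14\Delta$. By (c), every point of the open cube $(0,\frac{16}{11})^m$ is the projection of an interior point of $12\Delta$. The set $\rho(\frac14\Delta)$ contains $0$. By (a) and the effectivity of $\frac14\lambda-3\delta$, it also contains a point $b$ with all $b_i\ge3$. Therefore, for some $c\in\R^m$, the interior of $\Delta_v(K_Y)$ has an $\frac R{24}$-wide slice over every point of
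$$
U:=\bigcup_{0\le t\le1}\left(c+tb+\left(0,\tfrac{16}{11}\right)^m\right).
$$
Given $i$, choose $t$ such that the $i$-th side of the corresponding cube contains two integers. Each of the other sides contains at least one. So $U$ contains two lattice points that differ by the $i$-th basis vector.

The slices have dimension $3g-3-m\ge2g$. By (W3), the slice over a lattice point of $U$ contains at least $\lfloor R/24\rfloor^{2g}\ge g^{g/3}$ lattice points, and their differences generate $\Z^{3g-3-m}$. Thus the differences of the interior lattice points of $\Delta_v(K_Y)$ span $\R^{3g-3}$. Now apply part~(1) of Proposition~\ref{proposition:criterion}. Sections with distinct valuations are linearly independent, so $P_2(\oM_g)\ge g^{g/3}$. Moreover, there are $3g-3$ ratios of bicanonical forms with linearly independent valuations, so $\varphi_2$ is generically finite.

It remains to prove Proposition~\ref{proposition:step}.

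\subsection{Theta constants}\label{subsection:theta}

Let $\tZ:=\oM_{p,2m}$, and let $\iota\colon\tZ\to\oM_g$ be the map that glues the points $2i-1$ and $2i$ for $i=1,\dots,m$. Denote its image by $Z$. The normalization of $Z$ is $\tZ/G$, where $G=S_2\wr S_m$. At the generic point of $Z$ the space $\oM_g$ is smooth, and the conormal bundle of~$Z$ pulls back to $\bigoplus_{i=1}^mL_i$. Here $L_i$ is the product of the two cotangent lines at the $i$-th node.

Choose non-zero rational sections $t_i$ of $L_i$. A non-zero element $f$ of the local ring $\cO_{\oM_g,Z}$, of order $d$ along $Z$, has a $G$-invariant leading form
\begin{gather}\label{eq:leading form}
\sum_{e_1+\dots+e_m=d}c_et_1^{e_1}\cdots t_m^{e_m},\qquad c_e\in\C(\tZ).
\end{gather}
By Galois descent, every non-zero $G$-invariant form arises in this way.

Fix a rational section of $\lambda$ whose divisor $\Lambda$ does not contain $Z$ in its support. We use it to identify the sections of the multiples of $\lambda$ with rational functions. For $S\subset\{1,\dots,m\}$ let $\one_S\in\Z^m$ be the indicator vector and $t_S:=\prod_{i\in S}t_i$. The following construction is a variant of the classical product of all even theta constants (see e.g.~\cite{Tsu91}).

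\begin{lemma}\label{lemma:theta}
Let $0\le s\le m$ and $\beta_s:=8(1+2^{-p-s})$. For infinitely many $k$ there is a section $F_{s,k}$ of $\beta_sk\lambda$ whose leading form is $\sum_{|S|=s}c_St_S^k$, with all $c_S\ne0$.
\end{lemma}
\begin{proof}
Fix $g$ stable one-pointed curves of genus one, of which exactly the first $m$ are nodal. Attaching them to a stable $g$-pointed rational curve, we get a connected family of curves in $Z$. On the nearby smooth curves choose a symplectic basis of homology adapted to the $g$ tails, with the vanishing cycles of the nodal tails as the first $m$ $A$-cycles. Let $\tau$ be the period matrix.

On the deformation space of any curve of the family, the entries $\tau_{ij}$ for $i\ne j$, the entries $\tau_{ii}$ for $i>m$, and the functions $q_i=e^{2\pi\sqrt{-1}\tau_{ii}}$ for $i\le m$ are holomorphic. Moreover, $q_i$ is a smoothing parameter of the $i$-th non-separating node (see~\cite[Chapter~III]{Fay73}). So $Z$ is given there by $q_1=\dots=q_m=0$. For a characteristic $\epsilon=(\epsilon',\epsilon'')\in\{0,1\}^{2g}$ the theta series gives
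$$
\theta[\epsilon](\tau)=\widetilde\theta[\epsilon]\prod_{i=1}^mq_i^{\epsilon_i'/8},
$$
where $\widetilde\theta[\epsilon]$ is holomorphic in the $q_i^{1/2}$ and the remaining entries of $\tau$.

We claim that, for even $\epsilon$, the function $\widetilde\theta[\epsilon]$ does not vanish identically on $Z$. Since the family is connected, it is enough to check this near one of its curves. The number of indices $i$ with $\epsilon_i'=\epsilon_i''=1$ is even. Divide them into pairs, and choose the rational curve so that the two tails of each pair are attached to their own component with three special points. Smooth these two attaching nodes for each pair. The period matrix becomes block diagonal, with blocks of size one and two, and $\widetilde\theta[\epsilon]$ factors accordingly. A block of size one carries an even characteristic and contributes a non-zero factor. A block $\{i,j\}$ comes from an irreducible curve of genus two, so $\tau_{ij}$ is small and non-zero. It contributes $c\tau_{ij}+O(\tau_{ij}^2)$. Here $c\ne0$, because the derivative at the origin of the odd theta function of genus one, divided by $q^{1/8}$, does not vanish for $|q|<1$. The claim follows.

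Put $h:=p+s$. Let $W\subset\mathbb F_2^{2g}$ be the symplectic subspace of dimension $2h$ formed by the characteristics supported on the indices $1,\dots,s$ and $m+1,\dots,g$. Consider
$$
f:=\prod_{\epsilon\in W\text{ even}}\theta[\epsilon]^8.
$$
Its weight is $2^{h+1}(2^h+1)=\beta_s\ell$, where $\ell:=4^{h-1}$. The group $\mathrm{Sp}_{2g}(\Z)$ permutes the forms $\theta[\epsilon]^8$ of weight~$4$ through affine transformations of $\mathbb F_2^{2g}$ with symplectic linear parts~\cite[Chapter~V]{Igu72}. Let $f_\gamma$ run over the finitely many transforms of $f$. By the claim, the leading form of $f_\gamma$ is a non-zero multiple of a monomial $q^{e(\gamma)}$. The exponent $e_i(\gamma)$ is the number of even $\epsilon\in W$ at which a certain affine function $\phi_i$ is equal to $1$. The linear parts of $\phi_1,\dots,\phi_m$ are the pairings with $m$ independent and pairwise orthogonal vectors. At most $m-s$ of these vectors lie in $W^\perp$, since $W^\perp$ is symplectic of dimension $2(m-s)$. So at least $s$ of the functions $\phi_i$ are non-constant on~$W$. For such a function we have
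$$
e_i(\gamma)=\frac14\sum_{\epsilon\in W}\left(1+(-1)^{\epsilon'\cdot\epsilon''}\right)\left(1-(-1)^{\phi_i(\epsilon)}\right)=\frac{4^h+2^h\pm2^h}4\ge\ell.
$$
Hence $\sum_ie_i(\gamma)\ge s\ell$, and equality forces $e(\gamma)=\ell\one_S$ with $|S|=s$. Equality holds for $f$ itself.

The sum $\sum_\gamma f_\gamma^j$ is a Siegel modular form, and so gives a section of $\beta_sk\lambda$ with $k=j\ell$. The power sums of a non-empty finite collection of non-zero numbers cannot vanish for all large exponents. Therefore, for infinitely many $j$, the part of degree $sk$ of this section is non-zero and has the required shape. Since $G$ permutes the subsets $S$ transitively, all $c_S$ are non-zero.
\end{proof}

\subsection{Construction of the valuation}\label{subsection:valuation}

Let $X$ be the curve at the center of $u$. It is irreducible and has no automorphisms. Take the $2m$-th fiber power of the universal curve over the valuation ring of $u$. Its local ring at the generic point of the special fiber $X^{2m}$ is a valuation ring. This defines a $G$-invariant extension $u'$ of $u$ to $\C(\tZ)$, the Gauss extension. It has the same value group $\Gamma_u$ and the residue field $\C(X^{2m})$.

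We choose a point $\widetilde x=(x_1,\dots,x_m)\in(X\times X)^m$, consisting of $2m$ distinct smooth points of~$X$, subject to two countable families of non-empty open conditions.

The first family concerns jets. Suppose that
\begin{gather}\label{eq:jets}
(k-1)(2p-2)>r(j+1).
\end{gather}
Then the sections of $\omega_X^k$ take arbitrary $j$-jets at $r$ distinct smooth points $y_1,\dots,y_r$. So the symmetric sections of $\omega_X^k\boxtimes\omega_X^k$ take arbitrary $j$-jets at the $\binom r2\ge m$ points $(y_a,y_b)$, $a<b$. By semicontinuity, the same is true at $m$ general points of $X\times X$. (This is a standard type of estimate for multi-point Seshadri constants, cf.~\cite{Bir99}.) We require it at $x_1,\dots,x_m$ for all $j,k$ satisfying~\eqref{eq:jets}.

The second family concerns the sections $F_{s,k}$. For given $s$ and $k$, the terms $c_St_S^k$ are rational sections of line bundles, and $G$ permutes them. In local frames at the center of $u'$ they therefore have the same valuation, say $u(b)$ with $b\in\C(\oM_p)$. We require $\widetilde x$ to avoid the zeros and the poles of the residues of all $c_St_S^k/b$ on $X^{2m}$.

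Choose a local coordinate on $X$ at each of the $2m$ points. Order the monomials in these coordinates by total degree and then lexicographically. The least exponent is a full valuation of $\C(X^{2m})$. Composing $u'$ with it, we get a full valuation $w$ of $\C(\tZ)$ with center $\widetilde x$ and value group $\Gamma_u\times\Z^{2m}$. From now on we take the $t_i$ to be frames at $\widetilde x$. By the second family of conditions,
\begin{gather}\label{eq:ties}
\text{for each $F_{s,k}$ the value $w(c_S)$ does not depend on $S$.}
\end{gather}

Order the pairs $(e,\gamma)\in\Z^m\times(\Gamma_u\times\Z^{2m})$ first by $\sum e_i$, then by $\gamma$, and then lexicographically by~$e$. For a function $f$ with leading form~\eqref{eq:leading form} define
$$
v(f):=\min_{c_e\ne0}\,(e,w(c_e)).
$$
This gives a valuation of $\C(\oM_g)$. The same formula defines a valuation of $\C(\tZ)(t_1,\dots,t_m)$. Its stabilizer in $G$ is trivial, because the stabilizer of $\widetilde x$ is trivial. Hence its restriction to the field of $G$-invariants has the same value group. It follows that the value group of $v$ is the whole of $\Z^m\times\Gamma_u\times\Z^{2m}$, and $v$ is full. We use the basis given by this decomposition and by the chosen basis of $\Gamma_u$.

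The center of $v$ is the irreducible curve $\iota(\widetilde x)$. It has the same normalization as $X$, so $v$ is good. Property (a) is clear, since the leading form of the equation of $\delta$ is a multiple of $t_1\cdots t_m$.

\subsection{Directions along the stratum}

Here we prove (b). Let $D\sim_\Q\iota^*\kappa$ be a $G$-invariant effective $\Q$-divisor on $\tZ$. Then
\begin{gather}\label{eq:extension}
(0,w(D))\in\Delta_v(\kappa).
\end{gather}
Indeed, a multiple of $D$ is given by a section $\sigma$ on the normalization $\tZ/G$ of $Z$. Let $\sigma_0$ be a non-zero section of a multiple of $\kappa|_Z$ that lies in the conductor. Then $\sigma_0\sigma^j$ is a section on~$Z$. For large $j$ it extends to $\oM_g$, because $\kappa$ is ample. Letting $j\to\infty$, we get~\eqref{eq:extension}.

Let $\pi\colon\tZ\to\oM_p$ be the forgetful map. Denote by $\omega_j$ the pull-back of $\psi_1$ under the map $\tZ\to\oM_{p,1}$ that remembers the $j$-th point, and put $\Omega:=\sum_{j=1}^{2m}\omega_j$. Iterating the formula for the pull-back of $\kappa$ under a forgetful map, we get
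\begin{gather}\label{eq:kappa on stratum}
\iota^*\kappa=\pi^*\kappa+\Omega+\sum_{|J|\ge2}(|J|-1)\delta_{0,J},
\end{gather}
where $\delta_{0,J}$ is the divisor of curves with a rational tail carrying the points of $J$. The last sum is effective and $G$-invariant.

For a set $J$ of $p$ markings, the evaluation of holomorphic differentials at these points has non-zero determinant. So $\sum_{j\in J}\omega_j-\lambda$ is effective (cf.~\cite{Log03}). Averaging over $J$, we obtain a $G$-invariant effective divisor of class $\Omega-\frac{2m}p\lambda$. For a divisor $D$ on $\oM_p$ we have $w(\pi^*D)=(u(D),0)$. By~\eqref{eq:extension} and~\eqref{eq:kappa on stratum}, the body $\Delta_v(\kappa)$ contains a translate of
\begin{gather}\label{eq:base}
\{0\}\times\tfrac{2m}p\Delta_u(\lambda)\times\{0\}.
\end{gather}

Next, let $b\in\Q^{2m}$ with $0\le b_j<\frac{p-1}r$, and let $k$ be large and divisible. By~\eqref{eq:jets}, there is a symmetric section of $\omega_X^k\boxtimes\omega_X^k$ whose part of lowest degree at each $x_i$ is the monomial with exponent $k(b_{2i-1},b_{2i})$. The class $\omega_1+\omega_2+\frac1m\pi^*\kappa$ is ample on the fiber square of the universal curve over $\oM_p$, since $\omega_1+\omega_2$ is nef and relatively ample. So a power of our section extends to a symmetric section of a multiple of this class. Pull its divisor back to $\tZ$ along the $m$ pairs of points, add the results and rescale. We get a $G$-invariant effective divisor of class $\Omega+\pi^*\kappa$ on which $w$ takes the value $(0,b)$. Thus $\Delta_v(\kappa)$ also contains a translate of
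\begin{gather}\label{eq:fiber}
\{0\}\times\{0\}\times\left[0,\tfrac{p-1}r\right]^{2m}.
\end{gather}
By convexity, it contains a translate of the half-sum of~\eqref{eq:base} and~\eqref{eq:fiber}. This proves (b).

\subsection{Normal directions}

Finally, we prove (c). Fix $S_0\subset\{1,\dots,m\}$ and put $s:=|S_0|$. We single out the term $c_{S_0}t_{S_0}^k$ of $F_{s,k}$ by differentiating a bounded number of times. As in~\cite{EKL95}, this has a negligible effect on the divisor class.

Choose a rational function on $\oM_{p,2}/S_2$ that is regular at the $m$ distinct points $(X,x_i)$ and takes the value $2^i$ at the $i$-th of them. Let $\phi_i\in\C(\tZ)$ be its pull-back along the $i$-th pair of points, and put $\phi_S:=\sum_{i\in S}\phi_i$. The numbers $\phi_S(\widetilde x)$ are pairwise distinct. The endomorphism $t_i\mapsto\phi_it_i$ is $G$-equivariant, so it descends to the conormal space of $Z$ at its generic point. Hence it is the linear part of a rational vector field $\xi$ on $\oM_g$ that is regular at the generic point of $Z$ and vanishes along $Z$. On leading forms, $\xi$ multiplies $c_St_S^k$ by $k\phi_S$. Consider the rational function
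$$
F_k':=\prod_{|S|=s,\ S\ne S_0}\left(\frac\xi k-\phi_S(\widetilde x)\right)F_{s,k}.
$$
In its leading form, $c_{S_0}$ is multiplied by a unit at $\widetilde x$, and every other $c_S$ is multiplied by a regular function vanishing at $\widetilde x$. By~\eqref{eq:ties}, we obtain $\rho(v(F_k'))=k\one_{S_0}$.

We have $\dv F_{s,k}+\beta_sk\Lambda\ge0$, and the order of our differential operator does not depend on~$k$. So there is an effective divisor $B$, independent of $k$, with $\dv F_k'+\beta_sk\Lambda+B\ge0$. Since $\lambda$ is big, we can enlarge $B$ and assume that $B\sim_\Q c\lambda$ for some $c>0$. Note that $\rho(v(\Lambda))=0$. Dividing by $\beta_sk+c$, we get
$$
\frac{k\one_{S_0}+\rho(v(B))}{\beta_sk+c}\in\rho(\Delta_v(\lambda)).
$$
The set on the right is compact. Letting $k\to\infty$, we see that it contains $\one_{S_0}/\beta_s$. In particular, it contains $0$. Since $p\ge5$, we have $\beta_s\le\frac{33}4$. By convexity, $\rho(\Delta_v(\lambda))$ contains all the vertices $\frac4{33}\one_{S_0}$, and therefore the whole cube. Proposition~\ref{proposition:step} and Theorem~\ref{theorem:main} are now established.

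\section{Examples}\label{section:examples}

For a smooth curve $Y$ of genus $h\ge2$ we have $\Delta_v(K_Y)=[0,2h-2]$. The interior of $\Delta_v(2K_Y)$ is $3$-wide, and Proposition~\ref{proposition:criterion} recovers the birationality of the tricanonical map. For $h=2$ the bicanonical map has degree two. So the assumption in part~(2) of that proposition does not imply birationality for $n=2$.

Now let $g\ge g_0$, and let $Y'$ be a smooth projective variety with a generically finite dominant rational map to $\oM_g$. Extend the valuation $v$ of Section~\ref{subsection:reduction} to a valuation $v'$ of $\C(Y')$. It is full, and its value group contains that of $v$ with finite index. Since pluricanonical forms pull back, $\Delta_{v'}(2K_{Y'})$ contains a translate of $\Delta_v(2K_Y)$. The larger lattice has a basis whose coordinates are of the form
$$
x_i'=d_ix_i+\sum_{j<i}c_{ij}x_j,\qquad d_i\in\Z_{>0}.
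$$
Such a change of coordinates preserves the property of being $3$-wide. Therefore, $|nK_{Y'}|$ defines a birational map for all $n\ge3$. This applies, for instance, to the moduli spaces of even and odd spin curves, of Prym curves, and of curves with a level structure.

\end{document}
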